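\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb{R}}
\newcommand{\scri}{\mathscr{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Jb}{\underline{J}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Creation of fermions with back reaction\\ and the complete evaporation of spherical black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We study the spherical collapse of massless fermions when the quantum energy-momentum tensor acts back on the metric. The model is the four-dimensional Einstein equation with the $s$-wave (Polyakov) tensor as source. We prove that every black hole formed in this model evaporates in finite time. The apparent horizon shrinks until it meets the singularity, which becomes naked, and future null infinity is incomplete. The metric extends continuously to the last ray, where the luminosity diverges and the Bondi mass stays finite. For a short pulse of large mass $M$ we prove, with explicit errors, that the radiation is thermal at the instantaneous Hawking temperature and that the mass obeys Hawking's law until a bounded time before the end. With $N$ fields the lifetime is $256\pi M^3/N\hbar$ to leading order. The proof rests on a monotonicity formula which needs no small parameter.

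\tableofcontents

\section{Introduction}

Hawking's paper of 1975 \cite{Haw} makes two predictions. A black hole formed by collapse emits thermal radiation, and this radiation carries off the mass of the hole in a time proportional to $M^3$. The first prediction has become a theorem in many situations. The spherically symmetric case was treated by Fredenhagen and Haag \cite{FH}, Bachelot \cite{Ba1,Ba2}, Melnyk \cite{Me}, Drouot \cite{Dr} and Alford \cite{Al}. H\"afner \cite{Hae} proved it for Dirac fields outside a rotating charged star, and the Unruh state on the Kerr space-time was later constructed in \cite{GHW,HK}. In all these works the metric is given in advance, so the black hole keeps its mass and radiates forever.

The second prediction concerns the semiclassical Einstein equation $G_{ab}=8\pi\langle T_{ab}\rangle$, and much less is known about it (see the review \cite{dR}). Bardeen \cite{Bar} and Massar \cite{Ma} showed that slow evaporation is a self-consistent approximation. Meda, Pinamonti, Roncallo and Zangh\`\i\ \cite{MPRZ} derived a loss of mass from the trace anomaly, under hypotheses on the solution. It has also been argued that the back reaction prevents a horizon from forming \cite{KMY}. The standard closed model in four dimensions takes for $\langle T_{ab}\rangle$ the $s$-wave, or Polyakov, tensor \cite{FN}. Parentani and Piran \cite{PP} integrated this model numerically and observed Hawking's law.

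The end of the evaporation has mostly been studied in the two-dimensional CGHS model \cite{CGHS}. A modification of that model can be solved explicitly \cite{RST}. For the original equations, numerical work led to two competing pictures: a naked singularity \cite{Lo}, or a ``thunderbolt'', that is, a singularity spreading out to infinity \cite{HS}. The computations of Ashtekar, Pretorius and Ramazano\u glu \cite{APR} indicate that null infinity is incomplete, that the scalar curvature stays bounded on the last ray, and that a corrected Bondi mass stays positive. These authors put the resulting problems to mathematical relativists. For recent work in physics on four-dimensional models see \cite{LT,dRM,BE}. As far as we know, the global picture of an evaporating black hole has not been proved in any model that cannot be solved explicitly.

In this paper we prove both of Hawking's predictions, and determine the endpoint, for exact solutions of the model of Parentani and Piran. Precise definitions are in Section \ref{model}. The metric is
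\[ g=-\Omega^2\,du\,dv+r^2d\sigma^2, \]
where $d\sigma^2$ is the round metric, and it is flat for $v\le0$. During the interval $0\le v\le v_1$, $N$ massless Dirac fields carry an energy flux $F(v)\ge0$ in from past null infinity $\scri^-$. The total mass is $M=\int F\,dv$. We put $G=c=1$ and measure lengths in units of $\sqrt\alpha$, where $\alpha=N\hbar/12\pi$. The equations degenerate at $r=1$, and we consider the maximal solution with $r>1$. In this solution the outgoing light ray with label $u$ exists for $0\le v<V(u)$. We say that a black hole forms if some ray passes through the incoming matter but does not escape:
\begin{equation}\tag{BH}
v_1<V(u_b)<\infty\quad\text{for some }u_b.
\end{equation}
On future null infinity $\scri^+$ we denote by $t$ the Bondi time, by $M_B$ the Bondi mass, and by $\kappa=\frac d{dt}\log\frac{dt}{du}$ the rate of growth of the red-shift.

\begin{theorem}[Complete evaporation]\label{main}
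Assume {\rm(BH)}. Then there are $u_1<u_*\le u_b$ and $v_*\in(v_1,\infty)$ with the following properties.
\begin{itemize}
\item[(i)] The marginally trapped spheres in $\{v\ge v_1\}$ form a smooth timelike curve $\cA$, the apparent horizon, going from $(u_1,v_1)$ to $(u_*,v_*)$. Its radius decreases strictly to $1$.
\item[(ii)] The rays $u<u_*$ reach $\scri^+$. On $[u_*,u_b]$ the function $V$ is continuous and strictly decreasing, and $V(u_*)=v_*$. The scalar curvature diverges at the end of each ray $u\in[u_*,u_b]$, and at the end of $\cA$.
\item[(iii)] The Bondi time has a finite limit $t_*$ as $u\to u_*$. Thus $\scri^+$ is incomplete and the singularity $(u_*,v_*)$ is naked.
\item[(iv)] The functions $r$ and $\log\Omega$ have locally Lipschitz extensions to the last ray $\{u_*\}\times(v_*,\infty)$, along which $r>1$ and $r\to\infty$. The Hawking mass and the scalar curvature are bounded near each point of this ray. As $t\to t_*$, $M_B$ has a finite limit and $dM_B/dt\to-\infty$.
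\item[(v)] For all $t<t_*$ we have $M_B+\kappa/2\ge0$ and $\frac d{dt}(M_B+\kappa/2)=-\kappa^2/4$.
\end{itemize}
\end{theorem}

The second theorem gives a class of data satisfying (BH) and describes their radiation. Let $\omega$ be the state, let $\psi(\phi)$ be one of the outgoing fields on $\scri^+$ smeared with $\phi\in L^2(\R_t)$, and put $\epsilon(z)=z^{-2}\log z$.

\begin{theorem}[Hawking effect with back reaction]\label{law}
There are absolute constants $M_0$ and $C$ such that the following holds if $M\ge M_0$ and $v_1\le M/2$. Condition {\rm(BH)} is satisfied. If $t$ is normalized by $t(u_1)=0$, there is $t_c\in[t_*-C,t_*)$ such that for $0\le t\le t_c$ we have $M_B\ge2$ and
\begin{gather}
\frac{dM_B}{dt}=-\frac{1+O(\epsilon(M_B))}{64M_B^2},\qquad
\kappa=\frac{1+O(\epsilon(M_B))}{4M_B},\label{H1}\\
t_*-t=\tfrac{64}3M_B^3+O(M_B\log M_B),\qquad t_*=\tfrac{64}3M^3+O(M\log M).\label{H2}
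\end{gather}
If $\phi$ is supported in $[0,t_c]\cap[t-\ell,t+\ell]$ and $\ell\le M_B^3$, where $M_B=M_B(t)$, then
\begin{equation}\label{H3}
\Big|\omega\big(\psi^*(\phi)\psi(\phi)\big)-\big\langle\phi,(1+e^{8\pi M_B\,i\partial_t})^{-1}\phi\big\rangle\Big|
\le C\Big(\epsilon(M_B)+\frac\ell{M_B^3}\Big)\|\phi\|^2 .
\end{equation}
All implied constants are absolute.
\end{theorem}

In ordinary units the temperature is $\hbar/8\pi M_B$ and the lifetime is $256\pi M^3/N\hbar$. Estimate \eqref{H3} is the counterpart of the thermal limit of \cite{Hae}, with a temperature that is now determined by the dynamics. Theorem \ref{main} has no smallness assumption. Its last three items are the analogues, for the Einstein equations, of the properties found numerically in \cite{APR}. They also decide the alternative of \cite{HS} in this model: the singularity is naked, and the last ray carries only a weak singularity, with unbounded flux but finite energy.

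The limitations are those of the model. It is spherically symmetric and uncharged, and its source is not the full renormalized tensor of a four-dimensional field, since higher angular momenta and back-scattering are neglected. We do not treat that tensor, nor the CGHS equations. Theorem \ref{law} concerns the regime of small curvature. The last stage in Theorem \ref{main} shows where and how the semiclassical equations break down, and is not a prediction about quantum gravity.

\paragraph{Notations.}
Subscripts $u,v$ on functions denote partial derivatives, while $\tau_{uu},\tau_{uv},\tau_{vv}$ are tensor components. A \emph{ray} is a line $u=\text{const}$ and a \emph{cone} is a line $v=\text{const}$. We write $A\lesssim B$ for $A\le CB$, and $A\simeq B$ if also $B\lesssim A$. The positive constants $c,C$ may change from line to line.

\section{Strategy of the proof and organization of the article}

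\subsection{The analytic problem}
The global theory of spherical collapse \cite{Ch,Da} rests on the monotonicity given by energy conditions. Evaporation is possible only because these conditions fail. Moreover the solution must be followed for a time of order $M^3$, during which the red-shift grows exponentially in $M^2$. In the last stage no small parameter is left, and the sign of the Hawking mass is no longer under control.

\subsection{Strategy of the proof}
\begin{enumerate}
\item We write the equations as a semilinear system for two functions $X,Y$. Similar variables were used in two-dimensional dilaton gravity in \cite{dA,BC}. The only possible breakdown is $r\to1$.
\item The function $Y$ increases with $r$. We prove that $Y_{vv}-2Y_v(X_v-Y_v)$ is monotone along the untrapped part of each cone. This identity is the main new tool, and it replaces the energy condition. It shows that, once the matter has passed, rays can leave the trapped region but cannot enter it.
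\item The same identity with $u$ and $v$ exchanged makes the outgoing flux positive near a horizon that lives forever. Such a horizon would then shrink at a definite rate, which is absurd.
\item The identity also shows that $r$ moves away from $1$ fast enough near the endpoint for the equations to be integrated past it. This gives the last ray.
\item For large mass, the red-shift bounds the outgoing flux by the inverse square of the local mass, uniformly in time. Two quantities that are conserved on a Schwarzschild background are then almost conserved. They carry the temperature and the luminosity from $\cA$ to $\scri^+$.
\end{enumerate}

\subsection{Organization of the article}
Section \ref{model} presents the model and Section \ref{red} the identities. The characteristic Cauchy problem and null infinity are studied in Section \ref{cauchy}. Theorem \ref{main} is proved in Section \ref{proof} and Theorem \ref{law} in Section \ref{hawking}. The appendix contains the proof of local existence.

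\section{The model of the collapsing star}\label{model}

\subsection{Dirac quantum fields}
In the $s$-wave approximation the matter consists of $N$ massless Dirac fields on the $(u,v)$ plane with metric $-\Omega^2du\,dv$. Written as half densities, the incoming component of each field depends only on $v$ and the outgoing component only on $u$. For $v\le0$ we have $r=(v-u)/2$ and $\Omega=1$, and reflection at $r=0$ identifies the two components.

A gauge invariant quasi-free state is given by an operator $\Lambda$ on $L^2(\R_v)$ through $\omega(\psi^*(\phi)\psi(\phi))=\langle\phi,\Lambda\phi\rangle$. The vacuum corresponds to $\Lambda_0={\bf 1}_{(-\infty,0)}(i\partial_v)$, whose kernel is $\frac i{2\pi}(v-v'+i0)^{-1}$. We take $\Lambda=e^{i\chi}\Lambda_0e^{-i\chi}$, where $\chi$ is real and smooth, zero for $v\le0$ and constant for $v\ge v_1$. This is a pure Hadamard state, and its energy flux on $\scri^-$ is $F=\frac{N\hbar}{4\pi}\chi'^2$. For $u<0$ the outgoing component is in the vacuum of $i\partial_u$. About $F$ we shall only use that it is smooth, non-negative and supported in $[0,v_1]$.

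Put $\rho=\log\Omega$. With $\alpha=1$, the renormalized energy-momentum tensor is \cite{DFU,DU,FN}
\begin{equation}\label{tau}
\tau_{uu}=\rho_{uu}-\rho_u^2,\qquad \tau_{vv}=\rho_{vv}-\rho_v^2+F(v),\qquad\tau_{uv}=-\rho_{uv}.
\end{equation}

\subsection{The semiclassical Einstein equations}
The source is $T_{ab}=\tau_{ab}/4\pi r^2$, with no angular components. It is conserved. The equation $G_{ab}=8\pi T_{ab}$ reads
\begin{gather}
rr_{uv}+r_ur_v+\tfrac14\Omega^2=-\rho_{uv},\qquad r_{uv}+r\rho_{uv}=0,\label{ev}\\
r(r_{uu}-2\rho_ur_u)=-\tau_{uu},\qquad r(r_{vv}-2\rho_vr_v)=-\tau_{vv}.\label{con}
\end{gather}
The system \eqref{ev} can be solved for $r_{uv}$ and $\rho_{uv}$ when $r>1$. We put
\[ s=\sqrt{r^2-1},\qquad q=r/s>1,\qquad \nu=r_u,\qquad\lambda=r_v. \]

\subsection{Precise assumptions}
Let $\cR(u',v')=(-\infty,u']\times[0,v']$, with $u'<-2$. A \emph{solution} on this rectangle is a smooth pair $(r,\rho)$ with $r>1$ which satisfies \eqref{tau}--\eqref{con} and the following two conditions.
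\begin{itemize}
\item On $v=0$ it agrees with Minkowski space: $r=-u/2$, $\rho=0$, $\lambda=1/2$.
\item It is asymptotically flat at $\scri^-$: the functions $\bar r=r-(v-u)/2$, $\bar y=s(\lambda-\frac12)$ and $\rho$ are smooth in $(x,v)$ up to $x=0$, where $x=-1/u$, and $\bar r=\rho=0$ at $x=0$.
\end{itemize}
Solutions are unique by Proposition \ref{exist}. The union $\cQ$ of all rectangles carrying a solution is the \emph{maximal development}. The ray $u$ meets $\cQ$ in an interval $[0,V(u))$, and $V$ is non-increasing.

\section{Reductions}\label{red}

\subsection{The key identity}
Define
\[ X=\rho+\tfrac12r^2,\quad Y=\int_1^r\!\sqrt{r'^2-1}\,dr',\quad Z=X-Y,\quad y=Y_v=s\lambda,\quad W=Z_v. \]
Equations \eqref{ev} and \eqref{con} are equivalent to
\begin{gather}
X_{uv}=-\tfrac14\Omega^2,\qquad Y_{uv}=-\tfrac14q\,\Omega^2,\qquad\text{where }\Omega^2=e^{2X-r^2},\label{XY}\\
X_{uu}=X_u^2-Y_u^2,\qquad X_{vv}=X_v^2-Y_v^2-F.\label{XYc}
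\end{gather}
Together with the data on $v=0$, \eqref{XY} gives in all of $\cQ$
\begin{equation}\label{signs}
X_u<0,\qquad Y_u\le-\tfrac12s(u,0)<0,\qquad y_u<0,\qquad W_u=\tfrac14(q-1)\Omega^2>0.
\end{equation}
In particular $\nu<0$. A sphere is trapped if $y<0$ and marginally trapped if $y=0$. Since $2Y=rs-\log(r+s)$, we have, with absolute constants,
\begin{equation}\label{eZ}
e^{2Z}=\Omega^2(r+s)e^{r/(r+s)}\simeq r\Omega^2.
\end{equation}

\begin{lemma}[Key identity]\label{key}
Let $J=Y_{vv}-2Y_vZ_v$, $\Jb=Y_{uu}-2Y_uZ_u$ and $\Gamma=s^{-4}+2(q-1)^2$. Then
\begin{equation}\label{Jid}
J_u=\tfrac14\Omega^2\Gamma\,Y_v,\qquad \Jb_v=\tfrac14\Omega^2\Gamma\,Y_u.
\end{equation}
\end{lemma}
\begin{proof}
We have $q_v=-s^{-4}y$ and $\rho_v=W-(q-1)y$. Hence \eqref{XY} gives
\begin{align*}
\partial_u(y_v)&=-\tfrac14\Omega^2\big(2qW-2q(q-1)y-s^{-4}y\big),\\
\partial_u(2yW)&=-\tfrac14\Omega^2\big(2qW-2(q-1)y\big).
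\end{align*}
Subtracting gives the first identity. The second follows by exchanging $u$ and $v$.
\end{proof}

Note that $s^{-4}\le\Gamma\le\frac32s^{-4}$, because $0<q-1\le\frac12s^{-2}$. At $\scri^-$ both $W=\rho_v+(q-1)y$ and $W_v$ vanish. The second constraint in \eqref{XYc} reads $W_v-W^2+J=-F$, so $J=-F$ there. Integrating from $\scri^-$ we obtain
\begin{equation}\label{yv}
y_v=2yW+I-F,\qquad W=\frac14\int_{-\infty}^u\!(q-1)\Omega^2du',\qquad I=\frac14\int_{-\infty}^u\!\Omega^2\Gamma y\,du'.
\end{equation}

\subsection{Transport equations}
The Hawking mass $m$ is defined by $f=1-2m/r=-4\nu\lambda/\Omega^2$. We put
\[ \mu=\frac mq,\quad a=-\frac{\Omega^2}{2\nu},\quad\beta=\frac{am}{s^2},\quad E=\frac{\tau_{uu}}{q\nu^2},\quad n=\frac{\tau_{vv}}q,\quad w=-\frac{\rho_u}\nu . \]
Then $f=1-2\mu/s$ and $\lambda=af/2$. Along a cone we use $r$ or $s$ as parameter, with $\partial_r=\nu^{-1}\partial_u=q\,\partial_s$. Thus $\Omega^2du=-2a\,dr$, and
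\begin{equation}\label{cone}
\partial_sy=\frac a2,\qquad W=\frac12\int_r^\infty\! a(q-1)\,dr',\qquad I=\frac12\int_r^\infty\! a\Gamma y\,dr'.
\end{equation}

\begin{lemma}\label{transport}
Along cones we have
\begin{equation}\label{Tr}
\partial_r\log a=\frac Es,\qquad\partial_r\mu=\frac{fE}2,\qquad\partial_rn=\frac{3a^2f\mu}{2s^4},
\end{equation}
and along rays
\begin{equation}\label{Tv}
\mu_v=\frac na,\qquad\nu_v=\beta\nu,\qquad E_v=2\beta\Big(\frac3{2rs}-E\Big),\qquad w_v=\beta\Big(\frac1r-w\Big).
\end{equation}
On $v=0$ we have $\mu=E=w=0$. On $\scri^-$ we have $a=1$, $n=F$ and $\mu=\mathsf M(v):=\int_0^vF$. Finally, with $\gamma=q-\frac2{q+1}>0$,
\begin{equation}\label{JE}
J=\gamma\lambda^2-n,\qquad\Jb=(\gamma-E)\nu^2 .
\end{equation}
\end{lemma}
\begin{proof}
Solving \eqref{ev} gives
\begin{equation}\label{uv}
r_{uv}=-\frac{\Omega^2m}{2s^2},\qquad\rho_{uv}=\frac{\nu\lambda+\Omega^2/4}{s^2}=\frac{\Omega^2\mu}{2s^3},
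\end{equation}
and hence the equations for $\nu$ and $w$. The equation for $a$ is the first constraint in \eqref{con}. Differentiating the definition of $m$, and using \eqref{con}, \eqref{uv} and $\partial_r\log q=-1/(rs^2)$, we find
\[ \mu_u=-2\Omega^{-2}\lambda\,\tau_{uu}/q,\qquad\mu_v=-2\Omega^{-2}\nu\,\tau_{vv}/q. \]
By \eqref{tau}, $\partial_v\tau_{uu}=\Omega^2\partial_u(\Omega^{-2}\rho_{uv})$. Inserting \eqref{uv} and the formula for $\mu_u$ gives $\partial_v(\tau_{uu}/q)=-\frac32\Omega^2\mu\nu s^{-4}$. The same holds with $u$ and $v$ exchanged. These are the equations for $E$ and $n$.

Next, $J=(q-2s(r-s))\lambda^2+s(\lambda_v-2\rho_v\lambda)$ and $s(r-s)=1/(q+1)$. With \eqref{con} this gives the first formula in \eqref{JE}, and the second is symmetric. At $\scri^-$, $a=1$ by asymptotic flatness and $n=F$ by \eqref{JE}, so $\mu_v=F$.
\end{proof}

By \eqref{uv} the scalar curvature of $g$ is
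\begin{equation}\label{scal}
\mathrm{Scal}=-\frac{4\mu}{r^2s^3},\qquad\text{so that}\quad|\mathrm{Scal}|\ge\frac2{r^2s^2}\quad\text{where }y\le0.
\end{equation}

\section{The characteristic Cauchy problem}\label{cauchy}

\subsection{Existence and continuation}
\begin{proposition}\label{exist}
(a) Solutions are unique. For each $v'>0$ there is a solution on $\cR(u',v')$ if $-u'$ is large enough.

(b) The set $\cQ$ is open in $\{u<-2,\ v\ge0\}$, and $V>0$. If $V(u)<\infty$, then $\inf_{v<V(u)}s(u,v)=0$.
\end{proposition}
The proof is in Appendix \ref{app}. Combined with the key identity, the proposition shows that no ray becomes trapped after the matter has passed.

\begin{lemma}\label{escape}
Let $(u,v')\in\cQ$, $v'\ge v_1$ and $y(u,v')\ge0$. Then $V(u)=\infty$, and $y_v\ge I>0$ at $(u,v)$ for all $v\ge v'$.
\end{lemma}
\begin{proof}
At a point where $y\ge0$ we have $y>0$ further out on the cone, by \eqref{signs}. So $I>0$, and \eqref{yv} gives $y_v\ge I$ if $v\ge v_1$. Hence $y$ cannot return to zero, $s$ increases, and Proposition \ref{exist}(b) applies.
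\end{proof}

\begin{lemma}\label{far}
If $-u_0$ is large enough, then $V(u_0)=\infty$. On the ray $u_0$ we have, as $v\to\infty$,
\[ \Omega\simeq1,\qquad\lambda=\tfrac12+O(v^{-1}),\qquad\rho_v=O(v^{-2}),\qquad n=O(v^{-3}). \]
\end{lemma}
\begin{proof}
Let $\bar M=M+1$, and take $|u_0|/\bar M$ large. Suppose that on $\cR(u_0,v')$
\[ |\mu|\le3\bar M,\qquad|\log a|\le\tfrac12,\qquad s\ge12\bar M. \]
Then $\frac12\le f\le\frac32$ and $\lambda\simeq1$, so $r\simeq|u|+v$ and $\int|\beta|dv\lesssim\bar M/|u|$. From \eqref{Tv} and \eqref{Tr} we get, in this order,
\[ |\nu|\simeq1,\quad|E|\lesssim\frac{\bar M}{|u|^3},\quad|\log a|\lesssim\frac{\bar M}{u^2r},\quad|n-F|\lesssim\frac{\bar M}{r^3},\quad|\mu|\le e^{1/2}\Big(M+\frac{C\bar M}{u^2}\Big). \]
This improves all three assumptions. They therefore hold for all $v'$, and $V(u_0)=\infty$. The asymptotics follow from $\Omega^2=-2a\nu$, $\lambda=af/2$ and $\rho_v=\int_r^\infty a\mu s^{-3}dr'$.
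\end{proof}

\subsection{Future null infinity}
Fix $u_0$ as in Lemma \ref{far}. It can be taken as negative as we wish.

\begin{proposition}\label{scri}
Let $v_2\ge v_1$. Suppose that $y,s,\Omega,|\nu|$ lie between positive constants on a segment $[u_0,u_2)\times\{v_2\}\subset\cQ$. Then $\rho,\nu,\lambda,\rho_v,\mu$ are bounded on $[u_0,u_2)\times[v_2,\infty)$. As $v\to\infty$ we have, uniformly in $u$,
\[ r/v\to\tfrac12,\quad\lambda\to\tfrac12,\quad a\to1,\quad\rho_v=O(v^{-2}),\quad\Omega\to\Omega_\infty(u),\quad\mu\to M_B(u). \]
Moreover $w\to\kappa(u)$ and $E\to E_\infty(u)$ locally uniformly. Define the Bondi time by $dt=\Omega_\infty^2du$. Then
\begin{equation}\label{bondi}
\kappa=\frac d{dt}\log\frac{dt}{du},\qquad-4\frac{dM_B}{dt}=E_\infty=\kappa^2+2\frac{d\kappa}{dt}.
\end{equation}
For $u_0\le u'<u''<u_2$ we have, with an absolute constant $C$,
\begin{equation}\label{time}
t(u'')-t(u')\le C\,s(u',v_2)\log\frac{y(u',v_2)}{y(u'',v_2)} .
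\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{escape} the rays exist for all $v$, and $\partial_v(ye^{-2Z})=Ie^{-2Z}>0$ for $v\ge v_2$. With \eqref{eZ} this gives
\begin{equation}\label{B}
q\Omega^2\le CB(u)\lambda,\qquad B(u):=(r\Omega^2/y)(u,v_2),
\end{equation}
where $C$ is absolute and $B$ is bounded. Integrating \eqref{XY} in $v$ gives $|Y_u|\lesssim r$. Hence $|\nu|\lesssim1$ and $r=r(u_0,v)+O(1)$.

Since $0<y\le y(u_0,v)$, the function $\lambda$ is bounded, and so is $\Omega$ by \eqref{B}. Integrating \eqref{XY} in $u$ gives $y=y(u_0,v)+O(1)$, so $\lambda=\frac12+O(v^{-1})$. By \eqref{uv}, $\rho_{uv}=O(v^{-2})$. Therefore $\rho_v=O(v^{-2})$ and $\Omega=\Omega_\infty+O(v^{-1})$, with $\Omega_\infty\simeq1$.

It follows that $Y_u=-\frac14\Omega_\infty^2v+O(\log v)$ and $s=\frac12v+O(\log v)$. So $a=1+O(v^{-1}\log v)$, and $\mu=\frac s2(1-2\lambda/a)=O(\log v)$. Now \eqref{Tr} gives $n=O(v^{-3})$. By \eqref{Tv}, $\mu$ converges, $\beta=O(v^{-2})$, and $w$ and $E$ converge.

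The functions $\rho_u=-w\nu$, $\mu_u=\nu fE/2$ and $\rho_{uu}-\rho_u^2=qE\nu^2$ converge locally uniformly, and $\nu\to-\Omega_\infty^2/2$. This gives \eqref{bondi}. Finally, $\Omega_\infty^2\le CB$ by \eqref{B}, and $B=-4s\,\partial_u\log y$ on $v=v_2$. This gives \eqref{time}.
\end{proof}

\section{Proof of the main theorem}\label{proof}
In this section we assume (BH), and constants may depend on the solution.

\subsection{The apparent horizon}
By Lemma \ref{escape}, every point of $\cQ$ with $u\ge u_b$ and $v\ge v_1$ is trapped. The function $y(\cdot,v_1)$ decreases strictly from $+\infty$, so it has exactly one zero $u_1<u_b$. The rays $u<u_1$ have $y>0$ for all $v\ge v_1$.

Consider the set of those $u\ge u_1$ for which $y(u,\cdot)$ has a zero $v_A(u)\ge v_1$. The zero is unique, and $y_v>0>y_u$ there. The set is an interval because $y_u<0$, and it is open on the right by the implicit function theorem. So it equals $[u_1,u_*)$ for some $u_*\le u_b$. The function $v_A$ is smooth and increasing. Let $v_*\le\infty$ be its limit at $u_*$, let $u_A$ be its inverse, and put $s_A(v)=s(u_A(v),v)$. By \eqref{XY} and \eqref{yv},
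\begin{equation}\label{speed}
u_A'=\frac{4I}{q\Omega^2}>0,\qquad s_A'=-\frac{2I}a<0.
\end{equation}
Thus $\cA$ is timelike and shrinks. Each ray $u<u_*$ exists for all $v$ and is eventually untrapped, so Proposition \ref{scri} applies to it. The rays $u\ge u_*$ are trapped for $v\ge v_1$.

\begin{lemma}\label{persist}
Let $u'<u\le u_b$ and $v_1\le v'<v''$. Suppose that $V>v''$ on $[u',u)$, and that the ray $u'$ is trapped on $[v',v'']$. Then $V(u)>v'$.
\end{lemma}
\begin{proof}
Let $\tilde u\in[u',u)$. On $[v',v'']$ we have $y(\tilde u,\cdot)\le y(u',\cdot)\le-c$. On $[v_1,v']$ we have $y(\tilde u,\cdot)<0$ by Lemma \ref{escape}. Since $Y(\tilde u,v'')>0$, it follows that $Y(\tilde u,\cdot)\ge c(v''-v')$ on $[v_1,v']$. By continuity this bound holds on the ray $u$ as long as that ray exists. As $V(u)>v_1$, Proposition \ref{exist}(b) gives the result.
\end{proof}

Taking $u=u_*$, any $v'<v''<v_*$, and $u'\in(u_A(v''),u_*)$, we obtain $V(u_*)\ge v_*$.

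\subsection{The end of the evaporation}
\begin{lemma}\label{rate}
Let $v_1\le v<v_*$ and $u'<u_A(v)$. Suppose that $E\ge0$ on $[u',u_A(v)]\times\{v\}$, and that $\mu\le K$, $s\ge5K$ and $\frac12\le a\le2$ at $(u',v)$. Then $s_A'(v)\le-c$, where $c>0$ depends only on $K$.
\end{lemma}
\begin{proof}
On the segment, $a$ and $\mu$ increase with $r$ by \eqref{Tr}. So $a\le2$, $0<\mu\le K$ and $s_A\le2K$. Where $s\ge4K$ we have $f\ge\frac12$ and $d\log a=2\,d\mu/(fs)\le d\mu/K$, hence $a\ge1/(2e)$. Thus $a$ and $y=asf/2$ are bounded below on $4K\le s\le5K$. By \eqref{cone}, $I\ge c(K)$ on $\cA$, and we conclude by \eqref{speed}.
\end{proof}

\begin{proof}[Proof of (i) and (ii)]
Suppose that $v_*=\infty$. Then the ray $u_*$ exists forever and is trapped, so $r$ is bounded on it. By \eqref{signs}, $Z(u_*,v)-Z(u_0,v)$ increases with $v$. By \eqref{eZ} and Lemma \ref{far}, $Z(u_0,v)\to\infty$. Hence $\Omega(u_*,v)\to\infty$. On the ray $u_*$ both $\Gamma$ and $|Y_u|$ are bounded below, so \eqref{Jid} gives $\Jb(u_*,v)\to-\infty$.

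By continuity $\Jb<0$ on some segment $[u',u_*]\times\{v'\}$ with $u'<u_*$. As $\Jb$ decreases with $v$, \eqref{JE} shows that $E>0$ on $[u',u_*]\times[v',\infty)$. On the ray $u'$, Proposition \ref{scri} shows that $\mu$ is bounded, $s\to\infty$ and $a\to1$. Lemma \ref{rate} then gives $s_A'\le-c$ for all large $v$, which contradicts $s_A>0$. Therefore $v_*<\infty$.

Suppose next that $s_A\to s_*>0$. On a ray $u\in[u_1,u_*)$ the minimum of $s$ over $v\ge v_1$ is attained on $\cA$, so it exceeds $s_*$. By continuity $s\ge s_*$ on the ray $u_*$ for $v\ge v_1$. Then $V(u_*)=\infty$ and $y(u_*,v_*)=0$, contrary to the definition of $u_*$. Hence $s_A\to0$. In particular $(u_*,v_*)\notin\cQ$, so $V(u_*)=v_*$.

Each ray $u\in[u_*,u_b]$ is trapped for $v\ge v_1$ and has $V(u)<\infty$, so $s\to0$ along it. Since $Y_u\le-c$, the function $V$ is strictly decreasing on $[u_*,u_b]$. It is continuous from the right because $\cQ$ is open, and from the left by Lemma \ref{persist}. The divergence of the curvature follows from \eqref{scal}.
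\end{proof}

\subsection{The last ray}
\begin{proof}[Proof of (iii) and (iv)]
Fix $v_2>v_*$ and work in $[u_1,u_*)\times[0,v_2]$. Since $X_u<0$, the function $X$ is bounded above, and so is $\Omega$. By \eqref{XY}, $X_u$ is then bounded, and it follows that $\Omega\simeq1$. The main point is to bound $Y_u$.

By \eqref{signs}, $a=s\Omega^2/(2|Y_u|)\lesssim s$. For $v\ge v_A(u)$ we have $I(u,v)\ge I(u_1,v)\ge c$. So \eqref{speed} gives $(s_A^2)'\le-c$, and then
\[ u_A'(v)\gtrsim s_A(v)\gtrsim(v_*-v)^{1/2}. \]
Write $v_A=v_A(u)$. For $v_1\le v\le v_A$ we obtain
\[ -y(u,v)\gtrsim u-u_A(v)\gtrsim(v_A-v)^{3/2},\qquad Y(u,v)\gtrsim(v_A-v)^{5/2}. \]
For $v\ge v_A$, Lemma \ref{escape} gives $y\gtrsim v-v_A$ and $Y\gtrsim(v-v_A)^2$. Since $Y\simeq s^3$ in this region,
\[ s(u,v)\gtrsim|v-v_A(u)|^{5/6}\qquad\text{for }v_1\le v\le v_2. \]
For $v\le v_1$ we have $s(u,v)\ge s(u_b,v)\ge c$. Thus $\int_0^{v_2}q\,dv$ is bounded uniformly in $u$, and \eqref{XY} shows that $Y_u$ is bounded.

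Consequently $y,s,\Omega,|\nu|$ lie between positive constants on $[u_0,u_*)\times\{v_2\}$, and Proposition \ref{scri} applies with $u_2=u_*$. In particular $\Omega_\infty$ is bounded, which proves (iii). The functions $\mu$, $\nu$, $\lambda$, $\rho_v$ and $\rho_u=X_u-r\nu$ are bounded near each point of the last ray, and $r/v\to\frac12$ uniformly. This gives the Lipschitz extension and the bounds on the mass and the curvature. It also shows that $M_B$ is bounded.

It remains to prove that $E_\infty\to\infty$. Indeed $M_B$ is then eventually decreasing by \eqref{bondi}, and so has a limit. For $v_1\le v<v_*$,
\[ |y(u_*,v)|=\frac14\int_{u_A(v)}^{u_*}q\Omega^2du\lesssim\int_{u_A(v)}^{u_*}\frac{r|\nu|}{|Y_u|}\,du\lesssim1. \]
Hence $s(u_*,v)^3\lesssim v_*-v$, and $\int^{v_*}s(u_*,v)^{-4}dv=\infty$. By \eqref{Jid},
\[ -\Jb(u,v_2)\ge-C+c\int_0^{v_*}s(u,v)^{-4}dv, \]
and the right side tends to $\infty$ as $u\to u_*$, by monotone convergence. For $v\ge v_2$, \eqref{Jid} and \eqref{JE} give $E\nu^2\ge-\Jb(u,v_2)$. As $\nu$ is bounded, $E_\infty\to\infty$.
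\end{proof}

\subsection{Positivity of the mass}
The mass $M_B+\kappa/2$ and its balance law are the analogues of those introduced for the CGHS model by Ashtekar, Taveras and Varadarajan \cite{ATV}.

\begin{proof}[Proof of (v)]
The balance law is \eqref{bondi}. For the positivity let
\[ D=r^2+4\Omega^{-2}X_uX_v. \]
By \eqref{XYc}, $\partial_v(\Omega^{-2}X_v)=\Omega^{-2}(\lambda^2-\rho_v^2-F)$. With \eqref{XY} and $X_v=r\lambda+\rho_v$ this gives
\[ X_vD_v=(\lambda^2-\rho_v^2-F)D+s^2\rho_v^2+r^2F. \]
We have $D=0$ on $v=0$. Wherever $D\le0$ we have $X_v>0$, because $X_u<0$. There the equation above is a linear equation for $D$ with a non-negative source, so $D$ cannot become negative. Finally $D=r^2-f(r-w)(r+\rho_v/\lambda)$, and Proposition \ref{scri} shows that $D/(2r)\to M_B+\kappa/2$ as $v\to\infty$.
\end{proof}

\section{The Hawking effect}\label{hawking}
In this section $v_1\le M/2$, the mass $M$ is large, $u_b=-3M$, and all constants are absolute.

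\subsection{Formation of the black hole}
\begin{lemma}\label{pulse}
We have $V(u_b)>v_1$. On $\cR(u_b,v_1)$ we have $s\ge M$ and $\mu=\mathsf M(v)(1+O(M^{-2}))\ge0$. At $(u_b,v_1)$ we have $s\le2M$ and $y\le-M/10$.
\end{lemma}
\begin{proof}
Suppose that $|\mu-\mathsf M(v)|\le M/100$, $|\log a|\le1/100$ and $s\ge M$ on $\cR(u_b,v')$, where $v'\le v_1$. Then $|\lambda|\le0.52$, so $|r+u/2|\le0.26M$. Hence $s\ge1.2M$, $r\simeq|u|$ and $\int|\beta|dv\lesssim M^2u^{-2}$. Let $\mu^*(v)=\sup_{u\le u_b}|\mu(u,v)|$. From \eqref{Tv} and \eqref{Tr} we get
\[ |\nu|\simeq1,\qquad|E|\lesssim M^2u^{-4},\qquad|\log a|\lesssim M^{-2},\qquad|n-F|\lesssim M^{-3}\mu^*, \]
and then
\[ |\mu-\mathsf M(v)|\lesssim M^{-2}\mathsf M(v)+M^{-3}\int_0^v\mu^*dv'. \]
Since $\mathsf M$ is non-decreasing, Gronwall's lemma gives $\mu^*\le2\mathsf M$, and so $|\mu-\mathsf M|\lesssim M^{-2}\mathsf M$. This improves the assumptions. At $(u_b,v_1)$ we have $s\le1.76M$, and $y=\frac a2(s-2\mu)\le-M/10$.
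\end{proof}

\begin{lemma}\label{pos}
Let $(u',v')\in\cQ$, with $u'\le u_b$ and $v'\ge v_1$. Suppose that $\mu(u',v)>0$ for $v_1\le v\le v'$. Then $\mu>0$ on $(-\infty,u']\times[v_1,v']$, and $E\ge0$, $w\ge0$ and $a\le1$ on $\cR(u',v')$. If moreover $y(u',v')\ge0$, then at $(u',v')$
\begin{equation}\label{Eb}
n\le0,\qquad E\le\frac3{2\mu^2},\qquad w\le\frac1\mu .
\end{equation}
\end{lemma}
\begin{proof}
As long as $\mu\ge0$ we have $\beta\ge0$, so $E,w\ge0$ by \eqref{Tv} and $a\le1$ by \eqref{Tr}. On $v=v_1$ we have $\mu>0$ by Lemma \ref{pulse}, and on $\scri^-$ we have $\mu=M$ for $v\ge v_1$. Suppose that there is a first cone on which $\mu$ has a zero with $u\le u'$. On its trapped part $2\mu>s>0$. On the remaining part $\mu$ increases outwards by \eqref{Tr}. The inner end of that part is either marginally trapped or on the ray $u'$, so $\mu>0$ there. This is a contradiction.

Now let $y(u',v')\ge0$ and $\mu'=\mu(u',v')$. Then $\mu'\le M$ by \eqref{Tr}. On the part of the ray $u'$ where $v_1\le v\le v'$ and $y\ge0$, \eqref{Tr} gives $n\le0$. So $\mu$ decreases there, and $s\ge2\mu\ge2\mu'$. On the trapped part with $v\ge v_1$, which comes earlier, $s$ is larger than on leaving it. For $v\le v_1$ we have $s\ge M$. Hence $s\ge\mu'$ on the whole ray up to $v'$, and \eqref{Tv} gives the bounds on $E$ and $w$.
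\end{proof}

We call $(u',v')$ \emph{good} if it satisfies all the hypotheses of Lemma \ref{pos}, including $y\ge0$. Points further out on the cone of a good point are good.

\begin{lemma}\label{BH}
We have $V(u_b)<\infty$, so that {\rm(BH)} holds.
\end{lemma}
\begin{proof}
Follow the ray $u_b$ from $v_1$ as long as $y\le-M/20$. It is trapped, so $\mu>0$ on it, and $a\le1$ by Lemma \ref{pos}. Let $s_A$ be the value of $s$ at the zero of $y$ on the cone $v$. By \eqref{cone}, $y\le s/2$ outside this sphere, and $dr\le s\,ds$. Hence on the ray $u_b$
\[ y_v\le I\le\frac38\int_{s_A}^\infty\frac{ds'}{s'^2}\le\frac1s . \]
Also $dv=|dY|/|y|\le20s|ds|/M$ along the ray. So $y$ increases by at most $40$ in total, and $y\le-M/20$ holds as long as the ray exists. Since $Y>0$, the ray must end.
\end{proof}

Theorem \ref{main} now applies. Every point of $\cA$ is good, since its ray is trapped between $v_1$ and that point.

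\subsection{Estimates outside the horizon}
\begin{lemma}\label{conelem}
There is $\mu_1$ such that at every good point with $\mu\ge\mu_1$
\[ \tfrac12\le a\le1,\qquad W\gtrsim s^{-1},\qquad I\gtrsim s^{-2},\qquad|n|\lesssim\mu s^{-3}+\mu^{-2}s^{-2}. \]
\end{lemma}
\begin{proof}
Primes denote values further out on the cone. There $0\le f'\le1$, so \eqref{Tr} and \eqref{Eb} give $0\le d\mu'/ds'\le3/(4\mu'^2)$. Hence
\begin{equation}\label{growth}
0\le\mu'-\mu\le\min\Big(\frac{3s'}{4\mu^2},\ 2s'^{1/3}\Big).
\end{equation}
We have $-\log a=\int_r^\infty E'dr'/s'$. The part $s'\le2s$ contributes $O(\mu^{-2})$. For $s'\ge2s$ and $\mu$ large, \eqref{growth} gives $\mu'\le3s'/8$, so $f'\ge\frac14$. After an integration by parts, this part contributes
\[ \int_{2s}^\infty\frac{2\,d\mu'}{f's'}\le8\int_{2s}^\infty\frac{\mu'-\mu}{s'^2}\,ds'
\lesssim\int_\mu^{\mu^3}\frac{ds'}{\mu^2s'}+\int_{\mu^3}^\infty\frac{ds'}{s'^{5/3}}\lesssim\epsilon(\mu). \]
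Thus $a'\ge a\ge\frac12$ for $\mu$ large, and $y'\ge(s'-s)/4$. The bounds on $W$ and $I$ follow from \eqref{cone}. The bound on $n$ follows from \eqref{Tr} and \eqref{growth}.
\end{proof}

\begin{proposition}\label{ray}
There is $\mu_2$ with the following property. Let $u\in[u_1,u_*)$ and $\mu_A:=\mu(u,v_A(u))\ge\mu_2$. Then the points $(u,v)$ with $v\ge v_A(u)$ are good and satisfy $\mu_1\le\mu\le\mu_A$. With $\epsilon=\epsilon(\mu_A)$ we have, on this ray,
\[ M_B=\mu_A(1+O(\epsilon)),\qquad\kappa=\frac{1+O(\epsilon)}{4\mu_A},\qquad\frac{dM_B}{dt}=-\frac{1+O(\epsilon)}{64\mu_A^2}. \]
\end{proposition}
\begin{proof}
Take $\mu_2\ge2\mu_1$, and follow the ray from $v_A=v_A(u)$ as long as $\mu\ge\mu_A/2$. These points are good, $\mu\le\mu_A$ by \eqref{Eb}, and $s\ge2\mu_A$. While $s\le4\mu_A$, \eqref{yv} and Lemma \ref{conelem} give $y_v\ge c\,y/\mu_A+c/\mu_A^2$. Therefore
\[ \mu_A^{-1}\big(e^{c(v-v_A)/\mu_A}-1\big)\le y\le2\mu_A, \]
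and this stage lasts for a time $O(\mu_A\log\mu_A)$. Afterwards $f\ge\frac12$ and $\lambda\ge\frac18$. Consequently
\begin{equation}\label{ints}
\int_{v_A}s^{-j}dv\lesssim\mu_A^{1-j}\log\mu_A\quad(2\le j\le6),\qquad\int_{v_A}|\mu_v|\,dv\lesssim\epsilon\mu_A .
\end{equation}
The second bound uses $\mu_v=n/a$ and Lemma \ref{conelem}. For $\mu_2$ large it improves the assumption $\mu\ge\mu_A/2$. So \eqref{ints} holds on the whole ray, and the formula for $M_B$ follows.

Now put
\[ k=fw+\frac\mu{s^2},\qquad L=\frac{f^2E}4+\frac\mu{2s^3}-\frac{3\mu^2}{4s^4}. \]
On a fixed Schwarzschild background, and with $r$ in place of $s$, these are the two quantities conserved along outgoing rays (compare \cite{DFU}). Using \eqref{Tv}, $s_v=qaf/2$ and $f_v=\beta f-2\mu_v/s$, we find
\begin{align*}
k_v&=\beta f\Big(\frac1r-\frac1s\Big)+\mu_v\Big(\frac1{s^2}-\frac{2w}s\Big),\\
L_v&=\frac{3\beta f^2}{4s}\Big(\frac1r-\frac1s\Big)+\mu_v\Big(\frac1{2s^3}-\frac{3\mu}{2s^4}-\frac{fE}s\Big).
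\end{align*}
We have $|1/r-1/s|\le s^{-3}$ and $\beta\lesssim\mu_As^{-2}$. So \eqref{Eb} and \eqref{ints} give
\[ \int_{v_A}^\infty|k_v|\,dv\lesssim\epsilon\mu_A^{-1},\qquad\int_{v_A}^\infty|L_v|\,dv\lesssim\epsilon\mu_A^{-2}. \]
On $\cA$ we have $f=0$ and $s=2\mu_A$, so $k=1/(4\mu_A)$ and $L=1/(64\mu_A^2)$. As $v\to\infty$, $k\to\kappa$ and $L\to E_\infty/4=-dM_B/dt$.
\end{proof}

\subsection{Proof of Theorem \ref{law}}
Along $\cA$ the function $\mu_A=s_A/2$ decreases from $M+O(M^{-1})$ to $0$. Let $(u_c,v_c)$ be the point where $\mu_A=\mu_2$, and put $t_c=t(u_c)$. Proposition \ref{ray} gives \eqref{H1} on $[0,t_c]$, and also $M_B(0)=M(1+O(\epsilon(M)))$. We take $\mu_2$ so large that $M_B\ge2$ on $[0,t_c]$ and the relative errors in \eqref{H1} are at most $1/20$.

\paragraph{The last stage.}
On the ray $u_c$ we have, for $v\ge v_c$, the bounds $\mu\le\mu_2$, $\frac12\le a\le1$ and $\lambda\le\frac12$. By the proof of Proposition \ref{ray}, $s\ge5\mu_2$ on this ray once $v\ge v_c+C$. Since the points of $\cA$ are good, $E\ge0$ outside $\cA$ for $v<v_*$. Lemma \ref{rate} gives $s_A'\le-c$ for $v_c+C\le v<v_*$. As $s_A\le2\mu_2$ there, we conclude that $v_*-v_c\lesssim1$.

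It follows that $s\lesssim1$ and $y\lesssim1$ on the ray $u_c$ for $v_*\le v\le v_*+1$. For these $v$ and for $u_c\le u<u_*$, Lemmas \ref{escape} and \ref{conelem} give
\[ y_v(u,v)\ge I(u,v)\ge I(u_c,v)\ge c. \]
So $y(u,v_*+1)\ge c$, and \eqref{time} with $v_2=v_*+1$ gives $t_*-t_c\le C$. By \eqref{H1},
\[ dt=-\big(64M_B^2+O(\log M_B)\big)\,dM_B\qquad\text{on }[0,t_c]. \]
Integrating this proves \eqref{H2}.

\paragraph{The spectrum.}
We use the observation of \cite{BLSV} that a slowly varying $\kappa$ gives a thermal spectrum. Fix $t_0\in[0,t_c]$ and $\ell\le M_B(t_0)^3$, and put $\kappa_0=1/(4M_B(t_0))$. By \eqref{H1},
\[ \eta:=\sup_{[0,t_c]\cap[t_0-\ell,t_0+\ell]}\Big|\frac\kappa{\kappa_0}-1\Big|
\lesssim\epsilon(M_B(t_0))+\frac\ell{M_B(t_0)^3},\qquad\eta\le\frac14. \]
The outgoing field is in the vacuum of $i\partial_u$. Write $\dot u=du/dt$. In the variable $t$, the two-point function has the kernel
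\[ \frac12\delta(t-t')+\frac i{2\pi}\,\mathrm{p.v.}\,\frac1{h(t,t')},\qquad h(t,t')=\frac{u(t)-u(t')}{\sqrt{\dot u(t)\dot u(t')}} . \]
The operator $(1+e^{(2\pi/\kappa_0)i\partial_t})^{-1}$ has a kernel of the same form, with $h$ replaced by $h_0=\frac2{\kappa_0}\sinh\frac{\kappa_0(t-t')}2$. Since $\frac d{dt}\log\dot u=-\kappa$,
\[ h(t,t')=\int_{t'}^t\exp\Big(\frac12\int_{t''}^t\kappa-\frac12\int_{t'}^{t''}\kappa\Big)dt'', \]
and the same formula with $\kappa_0$ in place of $\kappa$ gives $h_0$. With $z=\kappa_0|t-t'|/2$ we therefore have $|\log(h/h_0)|\le\eta z$, and
\[ \Big|\frac1h-\frac1{h_0}\Big|\le\frac{\kappa_0(e^{\eta z}-1)}{2\sinh z}\lesssim\eta\kappa_0e^{-z/2}. \]
By Schur's test the difference of the two operators, compressed to the interval, has norm $O(\eta)$. This is \eqref{H3}, and Theorem \ref{law} is proved.\qed

\appendix
\section{Proof of Proposition \ref{exist}}\label{app}
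We use the standard theory of the Goursat problem for a system $U_{uv}=G(U)$, with $G$ smooth on an open set $\mathcal O$. Smooth data on two transversal null segments determine a unique smooth solution near these segments. The solution extends to a larger rectangle as long as it stays in a compact subset of $\mathcal O$. We apply this to \eqref{XY}, with $U=(X,Y)$ and $\mathcal O=\{Y>0\}$. The constraints propagate, because \eqref{XY} implies
\begin{equation}\label{prop}
\partial_u(X_{vv}-X_v^2+Y_v^2)=0,\qquad\partial_v(X_{uu}-X_u^2+Y_u^2)=0 .
\end{equation}

\paragraph{Part (a).}
Write $r=\frac1{2x}+\frac v2+\bar r$ and $y=\frac s2+\bar y$. By \eqref{yv}, every solution satisfies
\begin{equation}\label{ode}
\bar r_v=\frac{\bar y}s,\qquad\rho_v=W-(q-1)y,\qquad\bar y_v=2yW+I-F-\frac{qy}{2s},
\end{equation}
with zero data at $v=0$. Here $W$ and $I$ stand for the integrals in \eqref{yv}. The functions $xs$, $xy$, $q$, $(q-1)/x^2$ and $\Gamma/x^4$ are smooth in $(x,v,\bar r,\bar y)$ near $x=0$. Since $du=dx/x^2$, we have
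\[ \frac Wx=\frac14\int_0^1\Big(\frac{q-1}{x^2}\,e^{2\rho}\Big)(\theta x)\,d\theta, \]
and a similar formula for $I$.

Put $x=x_1\xi$ with $0\le\xi\le1$, and fix $j\ge3$. Then \eqref{ode} is an ordinary differential equation in the Banach space $C^j([0,1])^3$. Its right side is smooth in the unknowns and in the parameter $x_1$, including at $x_1=0$. This gives uniqueness near $\scri^-$, and hence everywhere by the Goursat problem. For $x_1=0$ the equation is
\[ \bar r_v=\rho_v=0,\qquad\bar y_v=\frac14\int_0^1e^{2\rho(\theta\xi)}d\theta-\frac14-F. \]
It has the global solution $\bar r=\rho=0$, $\bar y=-\mathsf M(v)$. By continuous dependence on $x_1$, \eqref{ode} has a solution on $[0,v']$ for small $x_1>0$. At $x=0$ this solution has $\bar r=\rho=0$.

We check that it solves the Einstein equations. By construction $Y_v=y$ and $Z_v=W$. The function $\Theta=y_u+\frac14q\Omega^2$ vanishes on $v=0$, and the computation in Lemma \ref{key} gives $\Theta_v=2W\Theta$. So $\Theta=0$, which together with $W_u=\frac14(q-1)\Omega^2$ is \eqref{XY}. The first constraint in \eqref{XYc} holds on $v=0$. The second reads $W_v-W^2+I=0$, and holds at $x=0$. Both propagate by \eqref{prop}.

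The solution is smooth in $v$ on each ray, so it is smooth for $x>0$ by the Goursat problem. It is smooth at $x=0$ because $j$ is arbitrary.

\paragraph{Part (b).}
Part (a) provides data on a distant ray $u'$ for any given interval of $v$. The Goursat problem then shows that $\cQ$ is open and that $V>0$. Let $V(u)<\infty$, and choose $u'<u$ with $V(u')>V(u)$. Suppose that $s\ge c>0$ on the ray $u$. On $[u',u]\times[0,V(u))$, \eqref{signs} shows that $Y$ lies between positive constants and that $X$ is bounded above. Then $\Omega$ is bounded, and \eqref{XY} bounds $X$ from below. So the solution extends beyond $V(u)$, a contradiction.\qed

\end{document}
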